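# The multivariate current status MLE: exact rate and a Gaussian limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that the nonparametric maximum likelihood estimator for bivariate current status data converges locally at rate $n^{1/3}$, as it does in dimension one. We show that this fails at almost every point. In every dimension $d\ge2$, the error has exact order $n^{-1/3}(\log n)^{(2d-1)/6}$, both globally and at all points outside a set of vanishing measure. At those points the estimator is asymptotically normal and centred at the truth.

## 1. The problem and the result

Let $d\ge2$ and $I=[0,1]^d$. A hidden vector $X\in I$ has law $\mu_0$, distribution function $F_0$ and density $f_0$. An independent inspection vector $T\in I$ has density $g$. We observe $n$ independent copies of $(T,\Delta)$, where $\Delta_j=1\{X_j\le T_j\}$. Let $P$ be their common law and $P_n$ their empirical measure.

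For $\delta\in\{0,1\}^d$ and a finite measure $\mu$ on $I$, put
$$O_\delta(t)=\{x\in I:1\{x_j\le t_j\}=\delta_j\text{ for all }j\},\qquad p_\mu(t,\delta)=\mu(O_\delta(t)),\qquad p_0=p_{\mu_0}.$$
An MLE $\hat\mu_n$ is any measurably chosen probability measure maximizing $P_n\log p_\mu$. Its distribution function is $\hat F_n$.

### Previous results

- For $d=1$, the MLE has local rate $n^{1/3}$ and a non-Gaussian (Chernoff) limit [GrW].
- For $d=2$, Song [S] proved consistency and a local minimax lower bound of order $n^{-1/3}$.
- Groeneboom [G] records the conjecture that the bivariate MLE has local rate $n^{1/3}$. He constructs a different estimator with this rate and leaves the rate and distribution theory of the MLE open.
- The best bound I know for the MLE is the Hellinger bound $O_P(n^{-1/3}(\log n)^{(5d-4)/6})$ of Gao and Wellner [GaW].

Global upper bounds of cube-root order, up to logarithms, are also known in related regression and density models [FGS, KKG].

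### New results

Define
$$r_n=n^{-1/3}(\log n)^{(2d-1)/6},\qquad w_\delta=\frac{g}{p_0(\cdot,\delta)},\qquad w=\sum_\delta w_\delta,\qquad \gamma=\Big(\frac{f_0}{w}\Big)^{1/3}.$$
Let $d_{BL}$ be the bounded Lipschitz distance between laws.

**Theorem.** *There is a sequence $s_n\asymp r_n$, depending only on $n$ and $d$, with the following properties. Suppose that $f_0$ and $g$ are continuous and strictly positive on $I$, and set*
$$Y_n(x)=\frac{\hat F_n(x)-F_0(x)}{s_n\gamma(x)}.$$

*(a) For every $m\ge1$,*
$$\int_{I^m}d_{BL}\Big(\mathrm{Law}\big(Y_n(x_1),\dots,Y_n(x_m)\big),\ \mathcal N(0,\mathrm{Id}_m)\Big)\,dx_1\cdots dx_m\longrightarrow0 .$$

*(b) The Hellinger distance between the densities $gp_{\hat\mu_n}$ and $gp_0$, and the error $\|\hat F_n-F_0\|_{L_2(I)}$, are both $O_P(r_n)$. For some $c>0$, both exceed $cr_n$ with probability tending to one.*

The number $s_n$ is the root mean squared error in an explicit Gaussian problem, defined in Section 3.

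By (a), $Y_n(x)$ is asymptotically standard normal uniformly over sets $E_n\subset I$ whose measure tends to one. Also, along a subsequence, $Y_n(x)\Rightarrow\mathcal N(0,1)$ for almost every $x$. This answers the question in [G].

**Corollary.** *Under the same assumptions, $n^{1/3}(\hat F_n(x)-F_0(x))$ is not tight, for Lebesgue almost every $x$.*

For $d=2$ the correct order is $n^{-1/3}\sqrt{\log n}$. Part (b) improves [GaW] by the factor $(\log n)^{(d-1)/2}$ and is sharp for each $(f_0,g)$.

The limit law holds in measure in $x$. I do not prove it at each prescribed point, nor do I prove that $s_n/r_n$ converges.

### Method

The starting point is the treatment of scale mixtures of uniform densities by Pavlides and Wellner [PW]. For mixtures of box indicators, the shape constraint is a sign condition on the mixed derivative, and optimality is a Fenchel inequality. A perturbation inside a small box is admissible whenever its mixed derivative does not overturn that sign.

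They insert one fixed tensor-product perturbation. We insert, in each of many boxes, the optimal *random* perturbation for a stationary Gaussian problem. The Fenchel inequality then forces the MLE to be close to this patchwork. The resulting logarithm is the one in their Conjecture 3b, which concerns a different model and is not treated here.

## 2. Noise on mixtures of boxes

Write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L_2(I)$. For small $\sigma>0$ put
$$L=\log(1/\sigma),\qquad r=r(\sigma)=\sigma^{2/3}L^{(2d-1)/6},\qquad N=\sigma^{-2/3}L^{-(d-2)/3}.$$
Then $r(n^{-1/2})\asymp r_n$, and
$$\sigma^2NL^{d-1}=\sigma N^{-1/2}L^{d/2}=r^2.\tag{1}$$

Let $\mathcal B$ be the set of mixtures of box indicators by signed measures of total variation at most one. It is closed under products. Up to a constant factor, it contains every product of piecewise $C^1$ functions of single coordinates. The function
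$$q_\delta=p_\mu(\cdot,\delta)-p_0(\cdot,\delta)$$
lies in $(\mu(I)+1)\mathcal B$, because $\{t:x\in O_\delta(t)\}$ is a box.

We use the classical hyperbolic cross decomposition, as in [B]. Let
$$e_k(x)=e^{2\pi ik\cdot x},\qquad \langle k\rangle=\prod_j\max(1,|k_j|),\qquad \Gamma_a=\{k\in\mathbb Z^d:\langle k\rangle\le a\}.$$
Let $\Pi_a$ be the Fourier projection onto $\Gamma_a$. Then $\#\Gamma_a\asymp a\log^{d-1}a$. The Fourier coefficients of a box indicator are at most $\langle k\rangle^{-1}$ in modulus. Hence, for every box $R$ and $a\ge2$,
$$\|1_R-\Pi_a1_R\|^2\lesssim a^{-1}\log^{d-1}a,\qquad \|\Pi_a1_R\|_\infty\lesssim\log^da.\tag{2}$$

Let $Z$ be white noise on $I$, and let $\omega$ be a bounded function. The functions $\omega1_R$ have polynomial covering numbers in $L_2$. So $Z(\Pi_a\cdot)$ converges uniformly on $\omega\mathcal B$, almost surely and in mean [D, Ch. 2]. We always use the resulting version of $Z$, which is linear and is $L_2$-continuous on $\omega\mathcal B$.

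A *noise* is a random linear functional of one of two types.

- **Gaussian:** $G(h)=\sigma Z(\omega h)$, with $|\omega|\le1$. Here put $b=1$.
- **Empirical:** $G(h)=(P_n-P)(\xi h(T'))$, with $\sigma=n^{-1/2}$. Here $\xi\in[-1,1]$ and $T'\in I$ are functions of one observation, and $P(\xi^2h(T')^2)\le b^2\|h\|^2$ for all $h$.

Other bounded weights are handled by scaling.

**Lemma 1.** *Let $\sigma^{1/2}\le M\le L$ and $\Pi=\Pi_{MN}$. Write $G(\Pi h)=\langle z,h\rangle$, with $z$ in the range of $\Pi$. Then*
$$E\|z\|^2\lesssim b^2Mr^2,\qquad E\sup_{h\in\mathcal B}|G(h-\Pi h)|\lesssim bM^{-1/2}r^2+\sigma^2L^{d+1}.$$
*For Gaussian noise, $E\|z\|^2\lesssim\|\omega\|^2Mr^2$, and the second bound also holds in root mean square.*

*Proof.* We have $E\|z\|^2=\sum_{k\in\Gamma_{MN}}E|G(e_k)|^2$. Each term is at most $\sigma^2b^2$, and equals $\sigma^2\|\omega\|^2$ in the Gaussian case. Now use (1).

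For the supremum it suffices to take $h=1_R$. In the Gaussian case, (2) and Dudley's entropy bound give $C\sigma(MN)^{-1/2}L^{d/2}$.

In the empirical case, the functions $\xi\,(1_R-\Pi1_R)(T')$ are bounded by $CL^d$. Their second moments are at most $v^2=Cb^2L^{d-1}/(MN)$. Their uniform $L_2$ covering numbers are at most $(Cn/\varepsilon)^C$: boxes form a VC class, and $\Pi1_R$ is $Cn$-Lipschitz in the endpoints of $R$ for the supremum norm. The maximal inequality for such classes [CCK, Cor. 5.1] gives $C(v\sqrt{L/n}+L^{d+1}/n)$. Use (1) again. ∎

Call an operator on $L_2(I)$ *thin* if it is a norm limit of finite sums of products $B_1\otimes\cdots\otimes B_d$ of bounded operators, each product having at least one compact factor. Thinness is preserved by adjoints, by composition with tensor products of bounded operators, and by multiplication by continuous functions. A thin operator $B$ satisfies
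$$\sum_{k\in\Gamma_a}\|Be_k\|^2=o(\#\Gamma_a)\qquad(a\to\infty).\tag{3}$$
Indeed, a compact factor $B_j$ sends $e^{2\pi ik_jx_j}$ to zero in norm as $|k_j|\to\infty$. The indices with $|k_j|$ bounded form a fraction $O(1/\log a)$ of $\Gamma_a$.

**Lemma 2.** *Let $\sigma\to0$.*

*(a) Let $G$ be a noise with $b=O(1)$, and let $B$ be a fixed thin operator. Suppose that $h\in C\mathcal B$ and $v$ are random, with $\|v\|=O_P(r)$ and $\|h-Bv\|=o_P(r)$. Then $G(h)=o_P(r^2)$. No independence is assumed, and $B=0$ is allowed.*

*(b) Suppose that $|\omega|\le1$ and $\|\omega\|\le\varepsilon$, for a fixed $\varepsilon\in(0,1]$. There is a random variable $\zeta$ with $E\zeta^2\lesssim1$ such that, for all $A>0$ and $h\in A\mathcal B$,*
$$|\sigma Z(\omega h)|\le\zeta\sqrt\varepsilon\,r\,(\|h\|+Ar).$$

*Proof.* For (a), fix $M$ and write
$$G(h)=\langle B^*z,v\rangle+\langle z,h-Bv\rangle+G(h-\Pi h).$$
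The covariance of $z$ is at most $\sigma^2b^2\Pi$, so (3) gives $E\|B^*z\|^2=o(r^2)$. The first two terms are therefore $o_P(r^2)$. Bound the third by Lemma 1 and let $M\to\infty$.

For (b), take $M=1/\varepsilon$ in Lemma 1. ∎

## 3. A stationary Gaussian problem

In this section $I$ is the torus. Let $J=J_1^{\otimes d}$, where $J_1=(1+\partial)^{-1}$ on the circle. Thus $J$ is convolution with the periodic extension of $\prod_je^{-x_j}/(1-e^{-1})$ from $[0,1)^d$. Set
$$K=\{J\mu-1:\mu\text{ a probability measure on the torus}\}.$$
This set is compact in $L_2$, convex and translation invariant. It contains $0$, lies in $C\mathcal B$, and consists of functions with integral zero. Define
$$U=U_\sigma=\arg\max_{v\in K}\big\{\sigma Z(v)-\tfrac12\|v\|^2\big\},\qquad s(\sigma)^2=E\|U\|^2,\qquad s_n=s(n^{-1/2}).$$
The maximizer is unique and satisfies the Fenchel inequality
$$\sigma Z(v)-\langle U,v\rangle\le\Lambda:=\sigma Z(U)-\|U\|^2\qquad(v\in K).\tag{4}$$
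Taking $v=0$ shows that $\Lambda\ge0$. The field $U$ is stationary and has integral zero, so $EU=0$.

We need one deep external result:
$$\log\mathrm{Cov}(K,\varepsilon)\asymp\varepsilon^{-1}\log^{d-1/2}(1/\varepsilon),\tag{5}$$
where $\mathrm{Cov}$ is the $L_2$ covering number. It follows from two known facts.

1. The embedding of the periodic mixed Sobolev space $\mathbf W_2^1=J^*L_2$ into $L_\infty$ has $k$-th entropy number of order $k^{-1}\log^{d-1/2}k$. The upper bound is in [B]. The lower bound is due to Talagrand and Temlyakov for $d=2$ [Ta, Te], and to Bilyk, Neumayer and Ullrich for all $d$ [BNU, Theorem 1.3(i)].
2. For a compact operator with Hilbert domain, the entropy numbers of the operator and of its adjoint agree up to universal factors in value and index [AMS].

Thus (5) holds for $K'=\{J\nu:\|\nu\|_{TV}\le1\}$. It holds for $K$ because $K+1\subset K'\subset K-K+[-1,1]$.

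**Lemma 3.** *For small $\sigma$:*

*(a) If $\Phi$ is $1$-Lipschitz on $L_2$, then $\Phi(U)-E\Phi(U)$ is sub-Gaussian with variance parameter $\sigma^2$.*

*(b) $E\|U-\Pi_{MN}U\|^2\lesssim M^{-1/2}r^2$ for $1\le M\le L$. Also, $E\|BU\|^2=o(r^2)$ for each thin $B$.*

*(c) $s(\sigma)\asymp r$ and $E\Lambda\le\sigma EZ(U)\lesssim r^2$.*

*(d) $s(\sigma')/s(\sigma)\to1$ if $\sigma\to0$ and $\sigma'/\sigma\to1$.*

*Proof.* (a) Let $U^{(a)}$ be the metric projection of $\sigma\Pi_aZ$ onto $K$. Adding the optimality inequalities for $U$ and $U^{(a)}$ gives
$$\|U-U^{(a)}\|^2\le2\sigma\sup_{v\in K}|Z(v-\Pi_av)|\to0.$$
Metric projection is $1$-Lipschitz, so (a) follows from Gaussian concentration.

(b) On the range of $\Pi_a$, the map $y\mapsto\Pi_a\mathrm{Proj}_K(y)$ is $1$-Lipschitz. It is the gradient of the convex function $y\mapsto\max_{v\in K}\{\langle y,v\rangle-\|v\|^2/2\}$. Its Jacobian $A$ is therefore almost everywhere symmetric with $0\le A\le\mathrm{Id}$, and so $A^2\le A$.

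By stationarity, $EU^{(a)}=0$. For real $e$ in the range of $\Pi_a$, the Poincaré inequality and Gaussian integration by parts give
$$E\langle U^{(a)},e\rangle^2\le\sigma^2E\|Ae\|^2\le\sigma^2E\langle Ae,e\rangle=\sigma E\big[Z(e)\langle U^{(a)},e\rangle\big].$$
Let $a\to\infty$ and sum over the real Fourier basis outside $\Gamma_{MN}$. By Lemma 1,
$$E\|U-\Pi_{MN}U\|^2\le\sigma EZ(U-\Pi_{MN}U)\lesssim M^{-1/2}r^2.$$

By (a), the covariance of $U$ is at most $\sigma^2\mathrm{Id}$. Hence (3) gives $E\|B\Pi_{MN}U\|^2=o(r^2)$ for fixed $M$. Letting $M\to\infty$ completes (b).

(c) Taking $M=1$ gives $s^2\le\sigma^2\#\Gamma_N+Cr^2\lesssim r^2$. Lemma 1 gives
$$\sigma EZ(U)\lesssim\sqrt M\,rs+M^{-1/2}r^2.\tag{6}$$
This proves the upper bounds.

For the lower bound, (5) gives $\log\mathrm{Cov}(K,r)\asymp r^2/\sigma^2$. For a large constant $C_1$, the quantity $\log\mathrm{Cov}(K,C_1r)$ is at most half as large. So some ball of radius $C_1r$, centred at a point $v_0\in K$, meets $K$ in a set whose entropy at scale $r$ is at least $cr^2/\sigma^2$. For $v\in K$ define
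$$W(v)=E\max\{Z(h):v+h\in K,\ \|h\|\le C_1r\}.$$
Sudakov's inequality gives $\sigma W(v_0)\gtrsim r^2$.

The function $W$ is concave and translation invariant. It is upper semicontinuous, by compactness of $K$, continuity of $Z$ and Fatou's lemma. Averages of the translates of $v_0$ over finer and finer grids tend to $0$ in $L_2$. Therefore $W(0)\ge W(v_0)$.

Compare $U$ with $\lambda$ times a maximizer in the definition of $W(0)$. For a small constant $\lambda>0$,
$$\sigma EZ(U)\ge\lambda\sigma W(0)-\tfrac12\lambda^2C_1^2r^2\gtrsim r^2.$$
Now (6), with $M$ a large constant, gives $s\gtrsim r$.

(d) Adding (4) for $\sigma$ and $\sigma'$ gives $\|U_\sigma-U_{\sigma'}\|^2\le(\sigma-\sigma')Z(U_\sigma-U_{\sigma'})$. Take expectations and use (c). ∎

**Lemma 4.** *As $\sigma\to0$, $U_\sigma(x)/s(\sigma)\Rightarrow\mathcal N(0,1)$. The law on the left does not depend on $x$.*

*Proof.* Take $M=L^{1/4}$, $\Gamma=\Gamma_{MN}$ and $U'=\Pi_{MN}U$. Let $A_j$ average the first coordinate over dyadic intervals of length $2^{-j}$. Put $d_j=(A_{j+1}-A_j)U'$ for $j\ge0$. By Lemma 3,
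$$E\|U-U'\|^2=o(s^2),\qquad E\|A_0U'\|^2\le\sigma^2\#\{k\in\Gamma:k_1=0\}\lesssim Mr^2/L=o(s^2).$$
By stationarity, it suffices to treat $\sum_jd_j(V)$, where $V$ is uniform on $I$ and independent of $Z$.

Let $\mathcal F_j$ be generated by $Z$, by $V_2,\dots,V_d$, and by the first $j$ binary digits of $V_1$. Then $d_j(V)$ is $\mathcal F_{j+1}$-measurable and has conditional mean zero given $\mathcal F_j$. Its square is $\mathcal F_j$-measurable.

Put $\alpha_j(l)=\min(|l|2^{-j},2^j/|l|)$, with $\alpha_j(0)=0$. Then
$$|(A_{j+1}-A_j)e_k|\lesssim\alpha_j(k_1),\qquad\sum_j\alpha_j(l)\lesssim1,\qquad\sum_{l\ne0}\frac{\alpha_j(l)}{|l|}\lesssim1.$$
For $l\ne0$, at most $CMNL^{d-2}/|l|$ elements of $\Gamma$ have $k_1=l$. So $\beta_j=\sum_{k\in\Gamma}\alpha_j(k_1)$ satisfies
$$\sigma^2\max_j\beta_j\lesssim Mr^2/L,\qquad\sigma^2\sum_j\beta_j\lesssim Mr^2.$$
By Cauchy–Schwarz,
$$d_j(x)^2\lesssim\beta_j\sum_k\alpha_j(k_1)|\langle U,e_k\rangle|^2,$$
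and this holds with any $L_2$ function in place of $U$. Thus the linear map $U\mapsto d_j(x)$ has squared norm $O(\beta_j)$. The map $U\mapsto(d_j(x))_j\in\ell_2$ has squared norm $O(\max_j\beta_j)$. Lemma 3(a) now gives, uniformly in $x$,
$$\mathrm{Var}\Big[\Big(\sum_jd_j(x)^2\Big)^{1/2}\Big]\lesssim\frac{Mr^2}L=o(s^2),\qquad\sum_jEd_j(x)^4\lesssim\frac{M^2r^4}L=o(s^4).$$

The value $d_j(x)^2$ depends on $x_1$ only through its dyadic interval of length $2^{-j}$. By stationarity, $Ed_j(x)^2$ is therefore independent of $x$. Consequently
$$\sum_jEd_j(x)^2=E\|U'-A_0U'\|^2\sim s^2.$$
So the sum of the conditional variances, divided by $s^2$, tends to one in probability, and Lyapunov's condition holds. The martingale central limit theorem [HH, Cor. 3.1] applies after truncating the series far enough out. ∎

## 4. The global rate and the likelihood expansion

For a finite measure $\mu$, put $\rho=p_\mu/p_0-1$ and $\varphi(\rho)=\rho-\log(1+\rho)$. For a subset $S$ of the observation space, define
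$$\ell(\mu;S)=(P_n-P)(\rho1_S)-P_n(\varphi(\rho)1_S).$$
On the whole space this equals $\ell(\mu)=P_n\log(p_\mu/p_0)-\mu(I)+1$. Normalizing $\mu$ can only increase $\ell$. Hence $\hat\mu_n$ maximizes $\ell$ over all finite nonnegative measures, and $\ell(\hat\mu_n)\ge0$.

Put $\psi(\rho)=\frac14\min(\rho^2,|\rho|)$, so that $\psi\le\varphi$. Let $H(\mu)=P\psi(\rho)$. For probability measures $\mu$, the squared Hellinger distance and each $\|q_\delta\|^2$ are at most $CH(\mu)$.

For an integer $\kappa\ge2$, let $D=D_\kappa=[2^{-\kappa},1-2^{-\kappa}]^d$.

**Lemma 5.** *We have $H(\hat\mu_n)=O_P(r_n^2)$. Moreover,*
$$\ell(\hat\mu_n;\{T\notin D\})\le\mathcal R_{n,\kappa}+o_P(r_n^2),$$
*where $\mathcal R_{n,\kappa}\ge0$, $E\mathcal R_{n,\kappa}\le c_\kappa r_n^2$, and $c_\kappa\to0$ as $\kappa\to\infty$.*

*Proof.* Partition $(0,1)$ at the points $2^{-k}$ and $1-2^{-k}$, $k\ge1$. A *cell* is a set $S=R\times\{\delta\}$, where $R$ is a product of these intervals. Put $p_S=\inf_Sp_0$ and $\pi_S=P(S)$. Since $p_0(t,\delta)\asymp|O_\delta(t)|$,
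$$p_0\asymp p_S\text{ on }S,\qquad|R|\lesssim p_S,\qquad\pi_S\asymp|R|p_S,\qquad\sum_S\pi_S^{1/3}<\infty.$$

The boxes with $|R|<n^{-2}$ have total volume $o(1/n)$. With probability tending to one they contain no observation, and then they contribute $o(1/n)$ to both $\ell$ and $H$. Discard them. There remain $O(\log^dn)$ cells.

*Step 1: a crude bound.* On each cell,
$$\ell(\mu;S)\le-P(\psi(\rho)1_S)+(P_n-P)\big((\rho-\psi(\rho))1_S\big).\tag{7}$$
Suppose that $p_\mu\le a$ on the closure of $S$, where $a\ge p_S$. All the sets $O_\delta(t)$ with $t\in R$ lie in the one corresponding to a corner of $R$. So $q_\delta$ agrees on $R$ with an element of $Ca\mathcal B$.

The function $\rho-\psi(\rho)$ is Lipschitz and vanishes at zero. Apply symmetrization, contraction, and the VC bound with envelope $1_S/p_0$. The supremum of the last term of (7) over these $\mu$ then has expectation at most
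$$Ca\,n^{-1/2}\pi_S^{1/2}/p_S\lesssim a\,n^{-1/2}.\tag{8}$$
Taking $a=1$ and summing gives $H(\hat\mu_n)=O_P(n^{-1/2}\log^dn)$. We may therefore restrict attention to probability measures with $H(\mu)\le n^{-2/5}$.

*Step 2: such measures satisfy*
$$p_\mu\lesssim p_0+n^{-1/5}.\tag{9}$$
By reflection, take $\delta=(1,\dots,1)$. If $v=\prod_jt_j$ is below $n^{-1/5}$, enlarge $t$ until $v=n^{-1/5}$. Let $A=\{j:t_j\le1/2\}$. Consider the box of points $t'$ with $t'_j\in[t_j,2t_j]$ for $j\in A$. Its volume is of order $v$.

For each such $t'$, the sum of $p_\mu(t',\delta')$ over those $\delta'$ equal to $1$ on $A$ is at least $p_\mu(t,\delta)$. The same sum for $p_0$ is $O(v)$. Integrating the inequality $p_\mu\le2p_0+4\psi(\rho)p_0$ over the box gives $v\,p_\mu(t,\delta)\lesssim v^2+H(\mu)$. This proves (9).

*Step 3: cells with $\pi_S<n^{-2/5}$.* Take $a=C(p_S+n^{-1/5})$. The left side of (8) is then $O(n^{-7/10})$. So the last terms of (7), summed over these cells, are $o_P(r_n^2)$.

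*Step 4: cells with $\pi_S\ge n^{-2/5}$.* Here $p_S\gtrsim n^{-1/5}$. By (9), $\rho$ is bounded, and so $\varphi(\rho)\ge c\rho^2$.

Rescale $R$ to $I$, and let $T'$ be the rescaled $T$. Then $\rho1_S=\xi h(T')$, where $\xi=1_Sp_S/p_0$, $h\in C\mathcal B$, and $P(\rho^21_S)\asymp\pi_S\|h\|^2$. Also $h^2\in C\mathcal B$ and $\|h^2\|\lesssim\|h\|$.

Apply Lemma 1 to the weights $\xi$ and $\xi^2$, with $b^2\asymp\pi_S$ and $M=\pi_S^{1/3}$. Uniformly in $\mu$,
$$|(P_n-P)(\rho1_S)|+|(P_n-P)(\rho^21_S)|\le a_S\,P(\rho^21_S)^{1/2}+b_S,$$
where $Ea_S^2+Eb_S\lesssim\pi_S^{1/3}r_n^2$. It follows that
$$\ell(\mu;S)\le\zeta_S-c'P(\rho^21_S),\qquad\zeta_S=C(a_S^2+b_S).$$

Sum over all cells and use $\ell(\hat\mu_n)\ge0$ to get the first claim. For the second, let $\mathcal R_{n,\kappa}$ be the sum of $\zeta_S$ over the Step 4 cells outside $D$. ∎

Call a sequence of random nonnegative measures *admissible* if their masses are at most $2$ and, for all $\delta$,
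$$\|q_\delta\|=O_P(r_n),\qquad\|q_\delta\|_\infty=o_P(1).$$
The MLE is admissible. Indeed, Lemma 5 implies weak convergence to $\mu_0$ in probability, and weak convergence to an absolutely continuous limit is uniform over boxes.

Put $q=q_{(1,\dots,1)}=F_\mu-F_0$ and $\epsilon_\delta=(-1)^{\#\{j:\delta_j=0\}}$. By inclusion–exclusion, $\epsilon_\delta q_\delta-q$ is a sum of functions that each omit a coordinate. Hence
$$\epsilon_\delta q_\delta-q=B_0(\epsilon_\delta q_\delta-q),\qquad B_0=\mathrm{Id}-(\mathrm{Id}-\mathrm{Av})^{\otimes d},\tag{10}$$
where $\mathrm{Av}$ averages over $[0,1]$. The operator $B_0$ is thin.

**Lemma 6.** *Fix $\kappa$. The data can be coupled with a white noise $Z$, depending on $n$, so that every admissible sequence satisfies*
$$\ell(\mu;\{T\in D\})=n^{-1/2}Z(\sqrt w\,1_Dq)-\tfrac12\sum_\delta\int_Dw_\delta q_\delta^2+o_P(r_n^2).$$

*Proof.* On $D$, $p_0$ is bounded below. So $\varphi(\rho)=(\frac12+o_P(1))\rho^2$ uniformly there. Since $q_\delta^2\in9\mathcal B$ and $\|q_\delta^2\|=o_P(r_n)$, Lemma 2(a) lets us replace $P_n$ by $P$ in the quadratic term.

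By (10) and Lemma 2(a), the linear term is $G(q)+o_P(r_n^2)$, where
$$G(h)=(P_n-P)(\xi h(T)),\qquad\xi=\epsilon_\Delta1_D(T)/p_0(T,\Delta).$$
Because $\sum_\delta\epsilon_\delta=0$, the variable $\xi h(T)$ is centred. Its variance is $\int_Dwh^2$. Thus $G$ has the same covariance as $G'(h)=n^{-1/2}Z(\sqrt w1_Dh)$.

Apply Lemma 1 to both functionals with $M=L$. Both remainders are $o_P(r_n^2)$, uniformly on $\mathcal B$. The corresponding vectors $z,z'$ have dimension $k=n^{1/3}L^{O(1)}$.

Zhai's theorem [Z, Theorem 1.1] concerns i.i.d. centred vectors in $\mathbb R^k$ of norm at most $\beta$. It says that their sum divided by $\sqrt n$ is within $W_2$-distance $5\sqrt k\,\beta(1+\log n)/\sqrt n$ of the Gaussian with the same covariance. Here $\beta=O(\sqrt k)$. So we can couple with $\|z-z'\|=O_P(kL/n)=o_P(r_n)$. Then $G(q)-G'(q)=o_P(r_n^2)$. ∎

## 5. The MLE is close to a patchwork of stationary solutions

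Fix $\kappa$. Constants in this section may depend on it. Let $Z$ be the white noise of Lemma 6.

### Construction

Let $\eta>0$ be small. Choose functions $\bar f,\bar w$, constant on the boxes of a finite partition of $D$ and zero outside $D$, such that on $D$
$$\bar f\le f_0\le(1+\eta)\bar f,\qquad\bar w\le w\le(1+\eta)\bar w.$$
For $\tau>0$, pack each box with disjoint equal open cubes $Q$. Their size is determined by
$$\bar w_Q\,|Q|\,m_Q^2=\tau^2,\qquad m_Q:=\bar f_Q|Q|.$$
Then $m_Q=\tau^{2/3}(\bar f_Q/\bar w_Q)^{1/3}$, and there are $O(\tau^{-2/3})$ cubes. For all $\tau<\tau_0(\eta)$, they can be chosen to cover all of $D$ except volume $\eta$.

Let $\theta_Q$ be the increasing affine map from the unit cube to $Q$. Write $[h]_Q=m_Q\,h\circ\theta_Q^{-1}$ on $Q$, and $[h]_Q=0$ elsewhere. Rescaling the restrictions of $Z$ to the cubes gives independent white noises $Z_Q$ on $I$. With $\sigma=n^{-1/2}/\tau$,
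$$n^{-1/2}Z(\sqrt{\bar w}\,[h]_Q)=\tau^2\sigma Z_Q(h),\qquad\int\bar w\,[h]_Q[h']_Q=\tau^2\langle h,h'\rangle.\tag{11}$$

Let $U_Q=J\mu_Q-1$ and $\Lambda_Q$ be the objects of Section 3 for the noise $\sigma Z_Q$. Choose $\chi=\chi_1^{\otimes d}$, with $\chi_1\in C_c^\infty(0,1)$, $0\le\chi_1\le1$ and $|\{\chi\ne1\}|\le\eta$. Define
$$u=\sum_Q[U_Q]_Q,\qquad\bar\chi=\sum_Q\chi\circ\theta_Q^{-1},\qquad u^*=\bar\chi u,\qquad\bar\Lambda=\tau^2\sum_Q\Lambda_Q.$$
For $n$ large depending on $\tau$, we have $\tau^2\sum_Qr(\sigma)^2\lesssim r_n^2$. By Lemma 3,
$$E\|u\|^2+E\bar\Lambda\lesssim r_n^2,\tag{12}$$
with a constant independent of $\eta$ and $\tau$.

Call a quantity $\mathcal E$ *negligible* if, for every $\varepsilon>0$,
$$\lim_{\eta\to0}\ \sup_{\tau<\tau_0(\eta)}\ \limsup_{n\to\infty}\ \Pr(|\mathcal E|>\varepsilon r_n^2)=0.$$
Write $\approx$, $\preceq$ and $\succeq$ for relations that hold up to negligible terms. Any term that is $o_P(r_n^2)$ for fixed $\eta,\tau$ is negligible.

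**Proposition 7.** *We have*
$$\tfrac12(\min g)\int_D(\hat F_n-F_0-u^*)^2\preceq\mathcal R_{n,\kappa}.$$

*Proof.* **Step 1: a competitor.** Put
$$\mu^*=\mu_0+\sum_Qm_Q\,(\theta_Q)_\#\big(\chi\cdot(\mu_Q-\mathrm{Leb})\big).$$
The subtracted part has density at most $\bar f\le f_0$. So $\mu^*$ is nonnegative, which is the sign criterion of [PW]. Its mass is at most $2$. Write $q^*_\delta$, $q^*$ and $\rho^*$ for the associated functions.

As distributions on the torus, $\mu_Q-\mathrm{Leb}=\prod_j(1+\partial_j)U_Q$. In one dimension,
$$\int_{-\infty}^x\chi_1(h+h')=(\chi_1h)(x)+\int_{-\infty}^x(\chi_1-\chi_1')h.$$
The formula for $\int_x^\infty$ has $-\chi_1h$ as its first term. In both cases the remaining integral is a compact operator into $L_2$ of any bounded interval. Taking tensor products gives
$$q_\delta^*=\epsilon_\delta u^*+\sum_QB_{Q,\delta}U_Q,$$
with thin operators $B_{Q,\delta}$ that do not depend on $n$. By Lemma 3(b),
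$$\|q_\delta^*-\epsilon_\delta u^*\|=o_P(r_n).\tag{13}$$
Each $\mu_Q$ tends weakly to Lebesgue measure in probability, since $\|U_Q\|\to0$. Hence $\mu^*$ is admissible.

The function $\rho^*$ vanishes unless $O_\Delta(T)$ meets $D$, and in that case $p_0$ is bounded below. By (13), $\|q^*_\delta1_{D^c}\|=o_P(r_n)$. Applying Lemma 2(a) to $q^*_\delta1_{D^c}$ and to its square gives $\ell(\mu^*;\{T\notin D\})=o_P(r_n^2)$. Lemma 6 now yields
$$\ell(\mu^*)\approx n^{-1/2}Z(\sqrt w1_Dq^*)-\tfrac12\int w\,u^{*2}.$$

We make three replacements in the noise term.

- Replace $\sqrt w1_D$ by $\sqrt{\bar w}$. The error is negligible by Lemma 2(b), (12) and (13), since $q^*\in3\mathcal B$.
- Replace $q^*$ by $u^*$. The error is $o_P(r_n^2)$ by Lemma 2(a) and (13).
- Replace $u^*$ by $u$. By (11), the error is $\tau^2\sum_Q\sigma Z_Q((1-\chi)U_Q)$. By Lemma 2(b), its expected absolute value is $O(\eta^{1/4}r_n^2)$.

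By (11) and the definition of $\Lambda_Q$, we have $n^{-1/2}Z(\sqrt{\bar w}\,u)=\bar\Lambda+\int\bar wu^2$. Since $\bar wu^2\ge wu^{*2}/(1+\eta)$,
$$\ell(\mu^*)\succeq\bar\Lambda+\tfrac12\int w\,u^{*2}.\tag{14}$$

**Step 2: the Fenchel inequality bounds the MLE.** Now let $q$ and $q_\delta$ refer to $\hat\mu_n$. Fix $Q$ and write $q1_Q=[h]_Q$. On the open unit cube, $\nu=\partial_1\cdots\partial_dh$ is the pullback of $(\hat\mu_n-\mu_0)/m_Q$. Therefore
$$\chi\nu+(1+\eta)\mathrm{Leb}\ge0.$$
Integration by parts shows that $\int\chi\,d\nu=o_P(1)$. So this measure has mass $1+\eta+o_P(1)$. With probability tending to one,
$$v:=J(\chi\nu)-\int\chi\,d\nu\ \in\ (1+2\eta)K.$$

In one dimension,
$$J_1(\chi_1h')=\chi_1h-J_1\big((\chi_1+\chi_1')h\big),$$
and $J_1$ is compact. Taking tensor products and subtracting the mean shows that $v=\chi h+Bh$, for a fixed thin $B$.

For fixed $\eta,\tau$, the function $v-\chi h$ lies in a fixed multiple of $\mathcal B$. Lemma 2(a) gives $\sigma Z_Q(v-\chi h)=o_P(r_n^2)$. Lemma 3(b) gives $\langle U_Q,Bh\rangle=\langle B^*U_Q,h\rangle=o_P(r_n^2)$. Applying (4) to $v/(1+2\eta)$ thus yields
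$$\sigma Z_Q(\chi h)\le\langle U_Q,\chi h\rangle+(1+2\eta)\Lambda_Q+o_P(r_n^2).$$
Multiply by $\tau^2$, sum over $Q$, and use (11) and (12):
$$n^{-1/2}Z(\sqrt{\bar w}\,\bar\chi q)\preceq\int w\,u^*q+\bar\Lambda.$$

The weight $\sqrt w1_D-\sqrt{\bar w}\,\bar\chi$ is bounded and has $L_2$ norm $O(\sqrt\eta)$. By Lemma 2(b), the left side may be replaced by $n^{-1/2}Z(\sqrt w1_Dq)$.

Lemma 3(b) also gives $\|B_0(w_\delta u^*)\|=o_P(r_n)$. Since $B_0$ is self-adjoint, (10) implies
$$\int w\,u^*q\approx\sum_\delta\int w_\delta u^*\epsilon_\delta q_\delta.$$
Use Lemmas 5 and 6 and complete the square:
$$\ell(\hat\mu_n)\preceq\mathcal R_{n,\kappa}+\bar\Lambda+\tfrac12\int w\,u^{*2}-\tfrac12\sum_\delta\int_Dw_\delta(\epsilon_\delta q_\delta-u^*)^2.\tag{15}$$

**Step 3.** Compare (14) and (15), using $\ell(\hat\mu_n)\ge\ell(\mu^*)$. Keep only the term $\delta=(1,\dots,1)$, and note that $w_\delta\ge\min g$. ∎

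## 6. Proof of the theorem

Lemma 3(c) gives $s_n\asymp r_n$. Put
$$a_n(\tau)=\tau^{2/3}s(n^{-1/2}/\tau).$$
For $n\ge n_0(\tau)$ we have $a_n(\tau)\asymp r_n$, with constants depending only on $d$. Let $\mathcal D_m(\tau)$ be the upper limit in $n$ of the integral in part (a), with $a_n(\tau)$ in place of $s_n$.

**Step 1: $\mathcal D_m(\tau)\to0$ as $\tau\to0$.** Fix $\varepsilon>0$. Recall that $\gamma>0$ in the interior of $I$ and that $c_\kappa\to0$. Choose $\kappa$ large and then $\eta$ small. Proposition 7 then gives, for all $\tau<\tau_0(\eta)$,
$$\limsup_n\int_I\Pr\big(|\hat F_n(x)-F_0(x)-u^*(x)|>\varepsilon\gamma(x)a_n(\tau)\big)\,dx\le\varepsilon.$$
We may also require that $|\{\bar\chi\ne1\}|\le\varepsilon$.

If $x\in Q$ and $\bar\chi(x)=1$, the formula for $m_Q$ gives
$$\frac{u^*(x)}{\gamma(x)a_n(\tau)}=(1+O(\eta))\,\frac{U_Q(\theta_Q^{-1}x)}{s(\sigma)}.$$
By Lemma 4, the last fraction is asymptotically standard normal, uniformly in $x$. Different cubes give independent variables. The $m$-tuples with two points in the same cube have measure at most $m^2\max_Q|Q|$, which tends to zero with $\tau$. This proves the claim.

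**Step 2: removing $\tau$.** Fix $\lambda>0$, and let $V$ be uniform on $I$ and independent of the data. By Step 1, for small $\tau$ and large $n$, the variable $(\hat F_n-F_0)(V)/\gamma(V)$ is nearly standard normal after division by either $a_n(\tau)$ or $a_n(\tau/\lambda)$. The ratio of these two numbers stays in a fixed compact subset of $(0,\infty)$. Therefore
$$\lim_{\tau\to0}\ \limsup_n\Big|\frac{a_n(\tau/\lambda)}{a_n(\tau)}-1\Big|=0.$$

This ratio is $\lambda^{-2/3}s(\lambda\sigma)/s(\sigma)$ at $\sigma=n^{-1/2}/\tau$. Consecutive values of $\sigma$ have ratio tending to one. So, by Lemma 3(d), the inner upper limit equals
$$\limsup_{\sigma\to0}\big|\lambda^{-2/3}s(\lambda\sigma)/s(\sigma)-1\big|.$$
This does not depend on $\tau$, so it is zero.

Taking $\lambda=1/\tau$ gives $a_n(\tau)/s_n\to1$ for every $\tau$. The upper limit of the integral in (a) thus equals $\mathcal D_m(\tau)$ for every $\tau$. By Step 1 it is zero, which proves (a).

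**Step 3: part (b).** The upper bounds follow from Lemma 5. Part (a) with $m=1,2$ shows that
$$\int_{[1/4,3/4]^d}\min(|Y_n(x)|,1)\,dx$$
converges in mean square to a positive constant. Since $\gamma$ is bounded below on this cube, $\|\hat F_n-F_0\|\ge cr_n$ with probability tending to one. Finally, $|p-p_0|\le2|\sqrt p-\sqrt{p_0}|$ for $p,p_0\in[0,1]$, and $g$ is bounded below. This gives the lower bound for the Hellinger distance. ∎
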